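\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\Mgn}{\mathcal{M}_{g,n}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Hg}{\mathcal{H}_g}
\newcommand{\Exc}{\mathcal{E}_{g,n}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Kodaira Dimension of Strata of Differentials in Fixed Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

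\begin{document}

\begin{abstract}
We study the birational geometry of the strata of meromorphic $k$-differentials when the genus is fixed and the partition varies. In every genus $g\geq2$ we prove that all but finitely many primitive non-hyperelliptic components, taken over all $k$ and all partitions, are of general type. If the length of the partition is fixed as well, all but finitely many of these components satisfy the Green--Griffiths--Lang conjecture, with an exceptional set that does not depend on the partition.
\end{abstract}

\maketitle

\section*{Introduction}

We work over $\cc$ and fix a genus $g\geq 2$. A \textit{partition} is a non-zero vector $\mu=(m_1,\ldots,m_n)\in\zz^n$ whose entries add up to $k(2g-2)$ for some integer $k$. We call $n$ its length and write $|\mu|=\max|m_i|$. The associated stratum is
$$\Hg(\mu)=\left\{[C,x_1,\ldots,x_n]\in\Mgn\ \middle|\ \sum m_ix_i\sim kK_C\right\}.$$
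Changing the sign of $\mu$, we may assume $k\geq0$. For $k=1,2$ we get the strata of abelian and quadratic differentials, and for $k=0$ the Hurwitz spaces of rational functions with prescribed orders of zeros and poles. Every component has codimension $g$ in $\Mgn$, except for those made of $k$-th powers of holomorphic abelian differentials, see \cite{Po,Sch}.

A component $X$ of $\Hg(\mu)$ is \textit{primitive} if it is not contained in a stratum $\Hg(\mu/d)$ with $d\geq2$ an integer. It is \textit{hyperelliptic} if at its general point $C$ is hyperelliptic and $\sum m_ix_i$ is invariant under the involution. We refer to \cite{KZ,Bo,AA} for the classification of components, which will not be used.

Work in small genus has so far produced rational curves. Barros \cite{Ba} used pencils on K3 and del Pezzo surfaces to show that many holomorphic strata with $g\leq 11$, and many quadratic strata with $g\leq6$, are uniruled. Bud \cite{Bu21,Bu24} enlarged both lists. Carasca and Robu \cite{CR} recently proved that meromorphic abelian strata with $2\leq g\leq5$ and small total pole order are unirational. Strata of general type have been found in larger genus by Gendron \cite{Ge}, by Chen, Costantini and M\"oller \cite{CCM} and by Bud, Chen and M\"oller \cite{BCM}. For instance, the odd component of $\Hg(2g-2)$ is of general type for $g\geq13$.

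Each genus carries infinitely many strata, and these results leave open how far uniruledness extends among them. We show that it is a finite phenomenon, already in genus two.

\begin{theorem}\label{main}
Fix $g\geq2$. For all but finitely many partitions $\mu$ with non-zero entries, $n$ and $k$ being arbitrary, every primitive non-hyperelliptic component of $\Hg(\mu)$ is of general type.
\end{theorem}

Thus such a component is of general type as soon as $k$, or the total order of its poles, exceeds a bound depending only on $g$. The smallest examples with $k=1$ are the non-hyperelliptic components of the threefolds $\mathcal{H}_2(a+2,-a)$ for $a\gg0$.

The restrictions on the genus and on the component are needed. In genus zero the strata are rational, and in genus one those of length at least three are covered by elliptic curves. A unirational component of $\Hg(\mu)$ of codimension $g$ reappears in every $\Hg(d\mu)$. The locus of hyperelliptic curves with two marked Weierstrass points is unirational, and it is a component of $\Hg(2g-2+2a,-2a)$ for every $a\geq1$. We do not determine the finite list of exceptions, so the theorem does not settle any individual holomorphic abelian stratum.

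Long partitions are handled by comparison with moduli spaces of pointed curves. The main case is that of fixed length, where we prove much more.

\begin{theorem}\label{GGL}
For $g\geq2$ and $n\geq1$ there is a proper Zariski closed subset $\Exc\subset\Mgn$ with the following properties, where $\mu$ runs over all partitions of length $n$.
\begin{enumerate}
\item[(i)] Every irreducible subvariety of $\Hg(\mu)$ of positive dimension that is not contained in $\Exc$ is of general type.
\item[(ii)] Every non-constant holomorphic map from $\cc$ to the closure $\overline{\mathcal{H}}_g(\mu)\subset\Mbar_{g,n}$ has image in $\Exc\cup\partial\Mbar_{g,n}$.
\item[(iii)] For all but finitely many $\mu$ with non-zero entries, no primitive non-hyperelliptic component of $\Hg(\mu)$ is contained in $\Exc$.
\end{enumerate}
\end{theorem}

The components in (iii) therefore satisfy the strong form of the Green--Griffiths--Lang conjecture. Since $\Mg$ is of general type for large $g$, we also get a statement in which the genus varies.

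\begin{corollary}\label{allgenera}
Among the primitive non-hyperelliptic components that dominate $\Mg$, taken over all $g\geq2$ and all partitions with non-zero entries, only finitely many are not of general type.
\end{corollary}

The idea of the proof is as follows. On $\Hg(\mu)$ the sections
$$P_i=(2g-2)x_i-K_C$$
of the Jacobian satisfy $\sum m_iP_i=0$. Dirichlet's theorem gives an integer vector $b$, of size bounded independently of $\mu$, that lies very close to the line $\rr\mu$. The section $\sum b_iP_i$ then has very small height, and away from finitely many strata it is not torsion of small order. Such a section forces the divisor $D$ of bad reduction to be small. An Arakelov inequality shows that $K+D$ is big by a uniform amount, and so $K$ is big. The whole argument takes place on a smooth model. It needs neither a description of the boundary of the strata nor an analysis of their singularities.

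\subsection*{Small Sections and Bad Reduction}

\begin{definition}
A \textit{model} is a smooth connected projective variety $Y$, a simple normal crossing divisor $\partial Y$, and a family of smooth $n$-pointed curves of genus $g$ over $Y^\circ=Y\setminus\partial Y$ whose moduli map extends to a morphism from $Y$ to the coarse space $\Mbar_{g,n}$. It has \textit{maximal variation} if this morphism is generically finite onto its image.
\end{definition}

Let $J\to Y^\circ$ be the Jacobian and $\lambda$ the Hodge class. Let $D$ be the sum of the components of $\partial Y$ around which the monodromy on $H_1(C,\zz)$ is non-trivial. The height of a section $P$ of $J$ is measured by the class $[\beta_P]\in H^{1,1}(Y,\rr)$ of its Betti form, recalled in \S\ref{boundary}. The \textit{degree} of an abelian subvariety $B$ of a principally polarized abelian variety $(A,\Theta)$ is $\Theta^{\dim B}\cdot B$. We write $\mathcal{S}_N\subset\Mg$ for the closed locus of curves whose Jacobian has a non-zero proper abelian subvariety of degree at most $N$.

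\begin{theorem}\label{small}
For $g\geq2$ and $\eta>0$ there is an integer $N_0=N_0(g,\eta)$ with the following property. Let $Y$ be a model and $P$ a section of $J$. Suppose that over some point of $Y^\circ$ the curve is not in $\mathcal{S}_{N_0}$ and the values of $P,2P,\ldots,N_0P$ are non-zero. Then
$$\eta\lambda+N_0[\beta_P]-D$$
is pseudoeffective.
\end{theorem}

The mechanism behind this statement comes from diophantine geometry. Hindry and Silverman \cite{HS} played small points against places of bad reduction with few components. Looper and Yap \cite{LY} extended their method to abelian varieties, using determinants of sections evaluated at small points, and proved the torsion and Lang--Silverman conjectures over function fields of complex curves. Gao and Gu \cite{GG} gave a second, explicit proof. They treat potentially good reduction by counting sections on infinitesimal neighbourhoods, as we do. We need an inequality of divisor classes on a base of any dimension, and we prove it directly with theta series. Statements like Theorem \ref{GGL}(i) and (ii) are known for abelian varieties with a full level structure of high level \cite{Na,Br20}. There one uses that every boundary divisor is highly ramified, which fails for strata.

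In Section \ref{sub} we deduce Theorem \ref{GGL}(i) from Theorem \ref{small}, which is proved in Section \ref{theta}. Section \ref{entire} treats entire curves. In Section \ref{strata} we study which components lie in the exceptional set, and prove Theorem \ref{GGL}(iii), Theorem \ref{main} and Corollary \ref{allgenera}.

\section{Subvarieties of General Type}\label{sub}

For real $(1,1)$-classes on a model we write $\alpha\preceq\alpha'$ if $\alpha'-\alpha$ is pseudoeffective, and we put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The $\qq$-divisor classes $\lambda$, $\delta$ and $\kappa=12\lambda-\delta$ are pulled back from $\Mbar_g$ and normalized as on the stack. The class $\omega_i$ is the pull back of $\psi$ under the map to $\Mbar_{g,1}$ that keeps only $x_i$. Recall that $\lambda$, $\kappa$ and $\omega_i$ are nef, and that $\kappa+\psi$ is ample on $\Mbar_{g,1}$ \cite{Co}. We regard $\delta$ as an effective $\qq$-divisor supported on $\partial Y$. In particular $0\preceq\delta\preceq12\lambda$.

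\subsection{Behaviour at the Boundary}\label{boundary}

Let $A\to Y^\circ$ be a principally polarized abelian scheme of relative dimension $h$. By Borel's extension theorem, its period map extends to a morphism from $Y$ to the Satake compactification. Let $\lambda_A$ be the pull back of the Hodge class, and let $D_A$ be the sum of the components of $\partial Y$ with non-trivial monodromy. Thus $\lambda_J=\lambda$ and $D_J=D$. The period map lifts locally to the Siegel space $\mathfrak{H}_h$ on all of $Y\setminus D_A$.

We recall the standard description of $A$ along a component $E$ of $\partial Y$, see \cite{FC,BLR}. Near a general point of $E$, that is, one outside a proper Zariski closed subset, choose coordinates $(t,w)$ with $E=\{t=0\}$. Put
$$e(h)=|\mathrm{GL}_{2h}(\zz/3\zz)|,\qquad t=s^{e(h)},\qquad \ell=-\log|s|.$$
On the $(s,w)$-polydisc the monodromy is unipotent, and $A$ extends to a semi-abelian scheme $G$, the identity component of the N\'eron model. For $s\neq0$ the fibres are $\cc^h/(\zz^h+\tau\zz^h)$, where
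$$\tau=\frac{\log s}{2\pi i}\,Q+\tau_0(s,w),\qquad Q=\begin{pmatrix}Q_0&0\\0&0\end{pmatrix}.$$
Here $Q_0$ is integral and positive definite, possibly of size zero, $\tau_0$ is holomorphic, and $\operatorname{Im}\tau_0$ is positive definite on $\ker Q$. The uniformization extends over $s=0$ as the exponential map of $G$. Hence sections of $G$ lift locally to holomorphic vectors $z(s,w)$, and $dz_1\wedge\cdots\wedge dz_h$ generates the Hodge line bundle. For $s$ small, the matrix $T=\operatorname{Im}\tau$ satisfies
\begin{equation}\label{T}
T\geq\frac{\ell}{4\pi}Q+c_0I\quad\text{for some }c_0>0,\qquad \log\det T=O(\log\ell).
\end{equation}

We call a smooth closed semipositive $(1,1)$-form on $Y^\circ$ \textit{tame} if near a general point of each $E$ it has a potential of size $O(\log\ell)$. By averaging, this can be checked on the $(s,w)$-polydisc.

We use two extension principles. First, a plurisubharmonic function on $\{t\neq0\}$ that is bounded above by $O(\log\ell)$ extends across $t=0$. Indeed, adding $\eps\log|t|$ and applying the maximum principle shows that it is locally bounded above. Second, closed positive $(1,1)$-currents extend across subvarieties of codimension two \cite{Ha}, and removing such a subvariety does not change $H^2$. It follows that a tame form $\alpha$ extends to a closed positive current on $Y$. This current has no mass on $\partial Y$, because its potentials have no logarithmic poles at general points of $\partial Y$. We denote its class by $[\alpha]$.

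\begin{lemma}\label{current}
Let $L$ be a line bundle on $Y$ and $\alpha$ a real linear combination of tame forms. Let $\varphi$ be the weight of a singular metric on $L|_{Y^\circ}$ with $dd^c\varphi+\alpha\geq0$. Suppose that near a general point of each $E$, in a local frame of $L$,
$$\varphi\leq a_E\log|t|^2+O(\log\ell).$$
Then $\sum a_EE\preceq L+[\alpha]$.
\end{lemma}

\begin{proof}
Let $\varphi'$ be a local potential of $\alpha$ of size $O(\log \ell)$. The function $\varphi+\varphi'-a_E\log|t|^2$ extends across $E$ as a plurisubharmonic function. Hence $dd^c\varphi+\alpha-\sum a_E[E]$ is a closed positive current outside a set of codimension two, and it extends to $Y$.
\end{proof}

There are two tame forms of interest. The first is the \textit{Siegel form}
$$\gamma_A=-dd^c\log\det T=\frac{i}{8\pi}\operatorname{tr}\left(T^{-1}d\tau\wedge T^{-1}d\bar\tau\right).$$
It is the curvature of the Hodge metric, so (\ref{T}) shows that it is tame and that $[\gamma_A]=\lambda_A$.

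The second is the \textit{Betti form} of a section $P$, see \cite{Mo}. Lift $P$ locally to $z=u+\tau v$ with $u,v$ real, and set
$$\mathbf{b}(z,\tau)=2\pi(\operatorname{Im}z)^{t}\,T^{-1}\operatorname{Im}z,\qquad \beta_P=dd^c\,\mathbf{b}(z,\tau)=\sum du_j\wedge dv_j.$$
This form is semipositive. Evaluated on a fixed complex tangent direction, $P\mapsto\beta_P$ is a positive semidefinite quadratic form on the group of sections tensored with $\rr$. Some multiple of $P$ extends to a section of $G$, and for this multiple $\mathbf{b}$ is bounded by (\ref{T}). So $\beta_P$ is tame.

\begin{lemma}\label{height}
There is a constant $C_1=C_1(g)$ such that $[\beta_{P_i}]\preceq C_1(\lambda+\omega_i)$ on every model.
\end{lemma}

\begin{proof}
Let $W^\circ$ be a component of the moduli space of one-pointed curves with level three structure. Normalize $\Mbar_{g,1}$ in $W^\circ$ and blow up centres over the boundary to get a model $W$. There is an effective divisor $F$ supported on $\partial W$ such that a multiple of $\kappa+\omega_1$ minus $F$ is ample. A large multiple of this ample class minus $[\beta_{P_1}]$ is K\"ahler. Thus, for some $a=a(g)$, the class $a(\kappa+\omega_1)$ contains a closed positive current $S$ that is smooth on $W^\circ$ and dominates $\beta_{P_1}$ there.

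Given $Y$ and $i$, choose a generically finite cover $\pi:Y'\to Y$, with $Y'$ smooth and projective, and a morphism $f:Y'\to W$ that generically classifies $(C,x_i)$. The closed positive current $\pi_*f^*S/\deg\pi$ has class $a(\kappa+\omega_i)$. It dominates $\beta_{P_i}$ on a dense Zariski open set, and hence everywhere, since $\beta_{P_i}$ has no mass on the complement. We can take $C_1=12a$.
\end{proof}

From now on $e=e(g)$. By Serre's lemma, every automorphism $\sigma$ of a principally polarized abelian variety of dimension $g$ satisfies $\sigma^e=1$.

\begin{lemma}\label{aut}
Let $\sigma\neq1$ be an automorphism of a principally polarized abelian variety $(A,\Theta)$ of dimension $g$. There is an abelian subvariety $B\neq A$ with $\chi(\Theta|_B)\leq e^g$ that contains $ex$ for every fixed point $x$ of $\sigma$.
\end{lemma}

\begin{proof}
Let $B$ be the image of $1+\sigma+\cdots+\sigma^{e-1}$. It is fixed pointwise by $\sigma$, so $B\neq A$, and it contains the points $ex$. Its complementary abelian subvariety is $B'=(1-\sigma)A$. The endomorphism $\sum\sigma^j$ is $e$ on $B$ and $0$ on $B'$, so $B\cap B'\subset B[e]$. Finally, $\chi(\Theta|_B)^2=|B\cap B'|$ by \cite[\S12.1]{BL}.
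\end{proof}

\subsection{Arakelov Inequalities}

The next lemma is a version of the inequality of Faltings and Deligne \cite{De} over a base of any dimension, compare \cite{Br20b}. The period map may have positive dimensional fibres.

\begin{lemma}\label{arakelov}
Let $Y$ be a model of maximal variation, and let $A=J\times A'$ be a product of principally polarized abelian schemes, of total relative dimension $h$. Then
$$\tfrac{2}{h}\lambda_A\preceq K_Y+D_A.$$
\end{lemma}

\begin{proof}
We may assume that $J$ has a level three structure. Indeed, the cover defining such a structure is \'etale over $Y\setminus D_A$. So a model $\pi:Y'\to Y$ of it satisfies $\pi_*(K_{Y'}+D_{\pi^*A})\preceq(\deg\pi)(K_Y+D_A)$, and we can push the inequality forward.

Let $p$ be the generic rank of the period map of $A$ and $\mathcal{F}\subset T_Y$ the saturated foliation tangent to its fibres. Then $K_Y=K_{\mathcal F}+L$, where $L\subset\Omega^p_Y$ is the saturated line bundle $\det(T_Y/\mathcal F)^\vee$.

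On a component of a general fibre the family of curves is constant, by Torelli's theorem and the level structure. This component maps generically finitely to $C^n$, so it is not uniruled. It follows that $K_{\mathcal F}$ is pseudoeffective. Otherwise, by \cite{BDPP}, the sheaf $\mathcal F$ has positive slope for some movable class. Its maximal destabilizing subsheaf is then a foliation of positive minimal slope, and such a foliation has algebraic, rationally connected leaves \cite[Thm. 1.1]{CP}.

It remains to show that $\frac2h\lambda_A\preceq L+D_A$. This is clear if $p=0$. Otherwise, for a local generator $\Omega$ of $L$ write
$$\gamma_A^p=\exp(\varphi)\cdot i^{p^2}\Omega\wedge\overline\Omega.$$
Then $\varphi$ is the weight of a singular metric on $L|_{Y^\circ}$. The Siegel metric has non-positive bisectional curvature. Its holomorphic sectional curvature is at most $-2/h$, in the normalization where the Ricci form is $-dd^c\log$ of the volume density. Up to a constant, $\exp(\varphi)$ is the squared norm of a holomorphic section of $\tau^*\bigwedge^pT_{\mathfrak H_h}$, so $\varphi$ is plurisubharmonic. Where the period map has rank $p$, the form $dd^c\varphi$ is the pull back of minus the Ricci form of its local image. Curvature decreases on submanifolds, so $dd^c\varphi\geq\frac2h\gamma_A$ there, and therefore on $Y^\circ$ as currents.

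At a general point of a component $E$ of $\partial Y$ the form $\Omega$ does not vanish. If $E\not\subset D_A$, then $\gamma_A$ is smooth there and $\varphi$ is bounded above. In every case $T^{-1}$ is bounded and $d\tau$ has at most a logarithmic pole, which gives $\varphi\leq-\log|t|^2+O(1)$. Lemma \ref{current} yields $-D_A\preceq L-\frac2h\lambda_A$.
\end{proof}

The class
$$H=\lambda+\omega_1+\cdots+\omega_n$$
is nef. If $Y$ has maximal variation, then $H$ is also big. To see this, let $p$ be the dimension of the image of $Y$ in $\Mg$. Since $\sum\omega_i$ is ample on $C^n$, we have $H^{\dim Y}\geq\lambda^p(\sum\omega_i)^{\dim Y-p}>0$. We bring the classes $\omega_i$ into the Arakelov inequality by the construction of Kodaira and Parshin.

\begin{lemma}\label{parshin}
Every model carries a principally polarized abelian scheme $A=J\times A'$, of relative dimension $h$ depending only on $g$ and $n$, such that
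$$\tfrac29H\preceq\lambda_A\qquad\text{and}\qquad D_A\preceq D+12\lambda.$$
\end{lemma}

\begin{proof}
For a pointed curve $(C,x)$, consider the triple covers $C'\to C$ that are totally ramified over $x$ and unramified elsewhere. They exist because a $3$-cycle is a commutator in $S_3$. Their monodromy group is $S_3$, so they have no automorphisms. Hence they are parametrized by a finite \'etale cover of the stack $\mathcal M_{g,1}$, and the product of all their Jacobians is a principally polarized abelian scheme over this stack. Let $A'$ be the product of its pull backs by $(C,x_1),\ldots,(C,x_n)$.

After a generically finite base change, each cover extends to an admissible cover $f:\mathcal C'\to\mathcal C$ of the stable one-pointed family $(\mathcal C,x_i)$, see \cite{ACV}. The relative dualizing sheaves satisfy $\omega_{\mathcal C'}=f^*(\omega_{\mathcal C}+\frac23x_i)$. Mumford's formula for $\mathcal C'$ gives
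$$12\lambda_{\mathcal C'}\succeq\kappa_{\mathcal C'}=3\left(\kappa+\tfrac43\omega_i-\tfrac49\omega_i\right)\succeq\tfrac83\omega_i.$$
Adding up and pushing forward to $Y$, we get the first inequality.

Let $E\subset\partial Y$ be a component that is not in $D$. The Jacobian has good reduction along $E$, so the curve has stable reduction without base change and $\ord_E\delta$ is an integer. If this integer is zero, every $(C,x_i)$ has good reduction, and so does $A$. Thus $D_A\leq D+\delta\preceq D+12\lambda$.
\end{proof}

\begin{proposition}\label{logbig}
There is $c=c(g,n)>0$ such that $cH\preceq K_Y+D$ on every model of maximal variation.
\end{proposition}

\begin{proof}
Apply Lemma \ref{arakelov} to the abelian scheme of Lemma \ref{parshin}, and then to $J$:
$$\tfrac{4}{9h}H\preceq\tfrac2h\lambda_A\preceq K_Y+D+12\lambda\preceq(1+6g)(K_Y+D).$$
We take $c=4/(9h(1+6g))$.
\end{proof}

\subsection{Approximating the Partition}\label{approx}

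Let $N_0=N_0(g,c/4)$ be given by Theorem \ref{small}. Choose an integer $q\geq2$ with $N_0n^2C_1/q^2\leq c/4$, and set
$$N=\max\left\{(2g-2)N_0q^n,\ (2g-2)e,\ g!\,e^g\right\}.$$
We define $\Exc$ to be the union of the preimage of $\mathcal S_N$ and of the finitely many strata $\Hg(\nu)\subset\Mgn$ with $|\nu|\leq N$. Here $\nu$ may have zero entries. This is a proper closed subset of $\Mgn$.

\begin{proof}[Proof of Theorem \ref{GGL}(i)]
First we check that a pointed curve with an automorphism $\sigma\neq1$ lies in $\Exc$. The automorphism acts non-trivially on the Jacobian and fixes $P_1$. The subvariety $B$ of Lemma \ref{aut} has degree at most $g!\,e^g$. Either $B\neq0$ and $[C]\in\mathcal S_N$, or $eP_1=0$ and the pointed curve lies in $\Hg((2g-2)e,0,\ldots,0)$.

Let $V\subset\Hg(\mu)$ be irreducible, of positive dimension and not contained in $\Exc$. By what we have just seen, $V\setminus\Exc$ carries a universal family. So $V$ is birational to a model $Y$ of maximal variation, on which $\sum m_iP_i=0$. By Dirichlet's theorem there are an integer $1\leq l\leq q^n$ and a vector $b\in\zz^n$ such that
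$$\eps_i=b_i-l\,\frac{m_i}{|\mu|}\quad\text{satisfies}\quad|\eps_i|\leq\frac1q\quad\text{for all }i.$$
In particular $\max|b_i|=l$. Put $P=\sum b_iP_i$. After tensoring with $\rr$ we have $P=\sum\eps_iP_i$, so the Cauchy--Schwarz inequality gives $\beta_P\leq nq^{-2}\sum\beta_{P_i}$ as forms. By Lemma \ref{height},
$$N_0[\beta_P]\preceq N_0n^2C_1q^{-2}H\preceq\tfrac c4H.$$

If $jP$ vanishes at a point for some $1\leq j\leq N_0$, then this point lies in $\Hg((2g-2)jb)\subset\Exc$. Also $\mathcal S_{N_0}\subset\mathcal S_N$. So Theorem \ref{small} applies, and
\begin{equation}\label{Dsmall}
D\preceq\tfrac c4\lambda+N_0[\beta_P]\preceq\tfrac c2H.
\end{equation}
Together with Proposition \ref{logbig}, this gives $\frac c2H\preceq K_Y$. Hence $K_Y$ is big.
\end{proof}

\section{Theta Functions and Bad Reduction}\label{theta}

We now prove Theorem \ref{small}. We begin with a special case of the zero estimates of Masser--W\"ustholz and Philippon \cite{MW,Ph}, and include its short proof.

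\begin{lemma}\label{zero}
Let $(A,\Theta)$ be principally polarized of dimension $g$, let $m\geq1$ and put $\Delta=g!\,m^g$. Assume that $A$ has no non-zero proper abelian subvariety of degree at most $\Delta$. Let $R\in A$ be such that $0,R,\ldots,\Delta R$ are distinct. Then no effective divisor $Z\equiv m\Theta$ contains all the points $0,R,\ldots,g\Delta R$.
\end{lemma}

\begin{proof}
By B\'ezout's theorem, the $m\Theta$-degrees of the irreducible components of any intersection of translates of $Z$ add up to at most $\Delta$. Suppose that $Z$ contains the points, and put
$$Z_j=\bigcap_{a=0}^{j\Delta}(Z-aR),\qquad 0\leq j\leq g.$$
These sets decrease and contain $0$, and $\dim Z_0=g-1$. So $\dim Z_j=\dim Z_{j+1}$ for some $j<g$. Let $W$ be a component of $Z_{j+1}$ of this dimension. The set
$$\Sigma=\{x\in A\mid x+W\subset Z_j\}=\bigcap_{w\in W}(Z_j-w)$$
is an intersection of translates of $Z$, and it contains $0,R,\ldots,\Delta R$. For $x\in\Sigma$, the translate $x+W$ is one of the finitely many components of $Z_j$. Hence $\Sigma$ is a finite union of cosets of the identity component $B\neq A$ of the stabilizer of $W$. The degree of $B$ is at most $\Delta$, so $B=0$. Then $\Sigma$ has at most $\Delta$ points, a contradiction.
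\end{proof}

\subsection{The Determinant}

Choose an integer $M\geq24/\eta$ and a multiple $m$ of $2e^g$ with $m\geq64e^{g+1}/\eta$. Put
$$r=m^g,\qquad\Delta=g!\,m^g,\qquad j_0=e\cdot(2^{eM})!,\qquad N_0=64e^{g+1}(g\Delta j_0)^2.$$
Write $D=D_1+D_2$, where $D_2$ collects the components with $\ord_E\delta>M$. Then
\begin{equation}\label{D2}
D_2\preceq\delta/M\preceq\tfrac\eta2\lambda.
\end{equation}

As $m$ is even, the $m$-th power $L_m$ of a symmetric theta line bundle on a fibre of $J$ does not depend on any choice. A basis of its sections is given by
$$\theta_\rho(z,\tau)=\sum_{v\in\rho+\zz^g}\exp\left(\pi im\,v^t\tau v+2\pi im\,v^tz\right),\qquad\rho\in\tfrac1m\zz^g/\zz^g.$$
Apply Lemma \ref{zero} to $R=j_0P$ in the fibre given by the hypothesis of the theorem. We find sections $R_1,\ldots,R_r$ among $0,R,\ldots,g\Delta R$ that impose independent conditions on $H^0(L_m)$ in this fibre. Lift them locally to vectors $z_1,\ldots,z_r\in\cc^g$ and define
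$$\varphi=\log\left|\det\big(\theta_\rho(z_a,\tau)\big)_{\rho,a}\right|^2-m\sum_{a=1}^r\mathbf b(z_a,\tau)+\frac r2\log\det T.$$

This is a well-defined function on $Y^\circ$. Indeed, $|\theta|^2\exp(-m\mathbf b)$ defines a metric on $L_m$ with translation invariant curvature, and such a metric is unique up to a scalar. For the Haar probability measure the $\theta_\rho$ are orthogonal, with squared norm $(2m)^{-g/2}(\det T)^{-1/2}$. Thus, up to a fixed constant, $\varphi$ is the logarithm of the squared norm of the determinant of an orthonormal basis evaluated at $R_1,\ldots,R_r$. This quantity depends neither on the basis nor on the scalar.

By construction $\varphi\not\equiv-\infty$, and
\begin{equation}\label{curv}
dd^c\varphi+\frac r2\gamma_J+m\sum_a\beta_{R_a}\geq0.
\end{equation}
Near a general point of any component of $\partial Y$, writing $v_0=T^{-1}\operatorname{Im}z$, we have
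$$|\theta_\rho(z,\tau)|\exp\left(-\tfrac m2\mathbf b(z,\tau)\right)\leq\sum_{v\in\rho+\zz^g}\exp\left(-\pi m(v+v_0)^tT(v+v_0)\right).$$
By (\ref{T}) the right-hand side is bounded independently of $z$. Therefore
\begin{equation}\label{trivial}
\varphi\leq O(\log\ell).
\end{equation}

\subsection{Vanishing along the Boundary}

\begin{proposition}\label{vanish}
Near a general point of a component $E$ of $D_1$,
$$\varphi\leq\frac{mr}{64e^{g+1}}\log|t|^2+O(\log\ell).$$
\end{proposition}

\begin{proof}
After the base change $t=s^e$, the dual graph of the special fibre of the regular semistable model has $e\cdot\ord_E\delta\leq eM$ edges. The order of the component group of the N\'eron model is the number of spanning trees of this graph \cite[\S9.6]{BLR}, so it is at most $2^{eM}$. Hence $(j_0/e)P$ extends to a section of $G$, and we can take all $z_a(s,w)$ holomorphic across $s=0$. Since $\mathbf b\geq0$, it suffices to show that
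\begin{equation}\label{goal}
\det\big(\theta_\rho(z_a,\tau)\big)=O\big(|s|^{mr/(64e^g)}\big).
\end{equation}

\textit{Case $Q\neq0$.} Let $Q[\rho]$ be the minimum of $v^tQv$ on $\rho+\zz^g$. The $z_a$ are bounded, so (\ref{T}) gives
$$|\theta_\rho(z_a,\tau)|\leq|s|^{mQ[\rho]/4}\sum_v\exp\left(-\pi mc_0|v|^2+2\pi m|v||z_a|\right)=O\big(|s|^{mQ[\rho]/4}\big).$$
Pair $\rho$ with $\rho'=\rho+(\frac12,0,\ldots,0)$. If $v\in\rho+\zz^g$ and $v'\in\rho'+\zz^g$, then $2(v-v')$ is an integer vector with odd first coordinate, so $Q$ takes a value at least $1$ on it. The parallelogram law gives $Q[\rho]+Q[\rho']\geq\frac18$. Thus $\sum_\rho Q[\rho]\geq r/16$, and the determinant is $O(|s|^{mr/64})$.

\textit{Case $Q=0$.} The determinant is now holomorphic in $(s,w)$, so we may fix $w$ and bound its order in $s$. Then $G$ is a family of abelian varieties over the $s$-disc. A generator of the deck group of $t=s^e$ acts on the central fibre $G_0$ by a polarized automorphism $\sigma$. We have $\sigma\neq1$ because the monodromy around $E$ is non-trivial. The section $(j_0/e)P$ is defined before the base change, so its value at $s=0$ is fixed by $\sigma$. By Lemma \ref{aut}, every $R_a$ meets $G_0$ inside one abelian subvariety $B$, of codimension $p\geq1$ in $G_0$ and with $\chi(\Theta|_B)\leq e^g$.

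Let $\mathcal I$ be the ideal of $B$ in $G$ and put $j=m/(2e^g)$. Let $U$ be the free $\cc\{s\}$-module with basis $(\theta_\rho)$, and let $U'$ be the kernel of
$$U\to H^0(G,L_m\otimes\mathcal O_G/\mathcal I^j).$$
The conormal bundle $\mathcal I/\mathcal I^2$ has rank $p+1$ and is an extension of trivial bundles. So $\mathcal O_G/\mathcal I^j$ has a filtration with $\binom{j+p}{p+1}\leq j^{p+1}$ quotients, each isomorphic to $\mathcal O_B$. Since $h^0(B,L_m)=m^{g-p}\chi(\Theta|_B)$ and $j\leq m$, we get
$$\dim_\cc U/U'\leq e^gj^{p+1}m^{g-p}\leq e^gj^2m^{g-1}=\frac{rj}{2}.$$
Every element of $U'$ vanishes to order at least $j$ at $s=0$ along each $R_a$. So the evaluation determinant of a basis of $U'$ has order at least $rj$. The change of basis from $U$ to $U'$ has a determinant of order $\dim_\cc U/U'$. Hence the determinant in (\ref{goal}) has order at least $rj/2=mr/(4e^g)$.
\end{proof}

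\begin{proof}[Proof of Theorem \ref{small}]
Apply Lemma \ref{current} to the trivial line bundle, using (\ref{curv}), (\ref{trivial}) and Proposition \ref{vanish}. As $\beta_{R_a}\leq(g\Delta j_0)^2\beta_P$, we obtain
$$\frac{mr}{64e^{g+1}}D_1\preceq\frac r2\lambda+mr(g\Delta j_0)^2[\beta_P].$$
By the choice of $m$ and $N_0$, this gives $D_1\preceq\frac\eta2\lambda+N_0[\beta_P]$. Now add (\ref{D2}).
\end{proof}

\section{Entire Curves}\label{entire}

Let $Y$ be a model of maximal variation and positive dimension, and let $f:\cc\to Y$ be holomorphic with Zariski dense image. We write $T_f(L)=T_f(r,L)$ for the Nevanlinna characteristic of a divisor class $L$, see \cite{NW}. For two functions of $r$, we write $F\lesssim F'$ if for every $\eps>0$
$$F\leq F'+\eps T_f(H)+O(\log r)$$
outside a set of finite measure. If $L\preceq L'$, then $L'-L+\eps H$ is big. Since $f$ is Zariski dense, the First Main Theorem gives $T_f(L)\lesssim T_f(L')$.

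Up to the value of the constant, the following analogue of Lemma \ref{arakelov} is a special case of a theorem of Brotbek and Brunebarbe \cite{BB}.

\begin{lemma}\label{SMT}
If $A\to Y^\circ$ is principally polarized of relative dimension $h$, then $\frac2hT_f(\lambda_A)\lesssim T_f(D_A)$.
\end{lemma}

\begin{proof}
The Hodge metric has logarithmic singularities along $\partial Y$ \cite[Ch. V, \S4]{FC}. By concavity of the logarithm and the First Main Theorem, $T_f(\lambda_A)$ therefore differs from
$$T_\gamma(r)=\int_1^r\frac{dx}{x}\int_{|\zeta|<x}f^*\gamma_A$$
by $O(\log T_f(H))$. Write $f^*\gamma_A=u\cdot i\,d\zeta\wedge d\bar\zeta$. We may assume $u\not\equiv0$. Away from $f^{-1}(D_A)$, the function $\log u$ is subharmonic and the curvature bound gives $dd^c\log u\geq\frac2hf^*\gamma_A$. At a point $\zeta_0\in f^{-1}(D_A)$, the Ahlfors--Schwarz lemma gives $u=O(|\zeta-\zeta_0|^{-2})$. Hence, as currents on $\cc$,
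$$dd^c\log u+[f^*D_A]\geq\tfrac2hf^*\gamma_A.$$
By Jensen's formula and the First Main Theorem,
$$\tfrac2hT_\gamma(r)\leq T_f(r,D_A)+\tfrac12\log\int_0^{2\pi}u\big(r\exp(i\vartheta)\big)\,d\vartheta+O(1).$$
Borel's calculus lemma bounds the logarithm above by $O(\log^+T_\gamma(r)+\log r)$ outside a set of finite measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GGL}(ii)]
Suppose that the image of a non-constant map $\cc\to\overline{\mathcal H}_g(\mu)$ is not contained in $\Exc\cup\partial\Mbar_{g,n}$. Its Zariski closure meets $\Mgn$ in a variety $V$ as in part (i), and the map lifts to a Zariski dense map $f:\cc\to Y$ to the model used there. Lemmas \ref{parshin} and \ref{SMT} give
$$\tfrac4{9h}T_f(H)\lesssim T_f(D_A)\lesssim T_f(D)+12T_f(\lambda)\lesssim(1+6g)T_f(D).$$
Combining this with (\ref{Dsmall}), we get $cT_f(H)\lesssim\frac c2T_f(H)$. Thus $T_f(H)=O(\log r)$ outside a set of finite measure. As $H$ is big, the same holds for an ample class, so $f$ extends to a morphism from $\pp^1$. Then $V$ is a rational curve, which contradicts part (i).
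\end{proof}

\section{Strata of General Type}\label{strata}

\subsection{The Conormal Space}

Tangent spaces in this section are those of the moduli stacks. The cotangent space of $\Mgn$ is $H^0(2K_C+\sum x_i)$. At a point of $\Hg(\mu)$, let $\xi$ be a meromorphic $k$-differential with divisor $\sum m_ix_i$ and define
$$\Phi_\mu:H^0(K_C)\to H^0\Big(2K_C+\sum x_i\Big),\qquad\alpha\mapsto\alpha\cdot d\log(\alpha^k/\xi).$$
If locally $\alpha=a\,dz$ and $\xi=\phi\,dz^k$, then $\Phi_\mu(\alpha)=(ka'-a\phi'/\phi)\,dz^2$, so this map is linear. The following computation is due to Polishchuk \cite{Po} and Schmitt \cite{Sch}.

\begin{lemma}\label{conormal}
The stratum $\Hg(\mu)$ is locally cut out by $g$ equations whose differentials span the image of $\Phi_\mu$.
\end{lemma}

\begin{proof}
The stratum is the zero locus of the section $kK_C-\sum m_ix_i$ of the Jacobian. Represent a tangent vector to $\Mgn$ by a vector field $v\,\partial_z$ on a punctured disc around an unmarked point. Up to sign, the derivative of the section is the class in $H^1(\mathcal O_C)$ of $\mathrm{Lie}_{v\partial_z}(\xi)/\xi=kv'+v\phi'/\phi$. Its pairing with $\alpha$ is
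$$\operatorname{Res}\,(kv'+v\phi'/\phi)\,a\,dz=-\operatorname{Res}\,v\,(ka'-a\phi'/\phi)\,dz.$$
So the transpose of the derivative is $\pm\Phi_\mu$.
\end{proof}

Assume that the entries of $\mu$ are non-zero, and let $X$ be a primitive component of $\Hg(\mu)$. The map $\Phi_\mu$ is injective unless $\xi$ is the $k$-th power of a holomorphic differential. By primitivity, this happens at a general point of $X$ only if $\mu$ is one of the finitely many positive partitions of $2g-2$. \textit{We exclude these from now on.} Then $X$ has codimension $g$, and its conormal space at a general point is the image of $\Phi_\mu$.

Since $m_i\neq0$, the quadratic differential $\Phi_\mu(\alpha)$ is regular at $x_i$ exactly when $\alpha(x_i)=0$. For $I\subset\{1,\ldots,n\}$, let $\pi_I:\Mgn\to\mathcal M_{g,n-|I|}$ forget the points indexed by $I$. By generic smoothness, at a general point of $X$ we have
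\begin{equation}\label{codim}
\operatorname{codim}\overline{\pi_I(X)}=h^0\Big(K_C-\sum_{i\in I}x_i\Big).
\end{equation}

\subsection{Hyperelliptic Strata}

The partitions $\nu$ with $X\subset\Hg(\nu)$, together with $0$, form a subgroup $\Lambda\subset\zz^n$.

\begin{lemma}\label{relations}
If $X$ is not hyperelliptic, then $\Lambda=\zz\mu$.
\end{lemma}

\begin{proof}
As $X$ is primitive, it is enough to assume that $\Lambda$ has rank at least two and show that $X$ is hyperelliptic. Some non-zero $\nu_0\in\Lambda$ then has sum zero. At a general point of $X$, let $f$ be the corresponding rational function and put $\vartheta=d\log f$. By Lemma \ref{conormal}, the conormal space of $X$ contains the image of $\Phi_\nu$ for every non-zero $\nu\in\Lambda$. It has dimension $g$ and $\Phi_{\nu_0}(\alpha)=-\alpha\vartheta$, so it equals $\vartheta\cdot H^0(K_C)$.

Let $\nu\in\Lambda$ be any element not proportional to $\nu_0$, and let $\xi$ be the corresponding $l$-differential. There is an endomorphism $U$ of $H^0(K_C)$ with $\Phi_\nu(\alpha)=\vartheta\cdot U\alpha$, that is,
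\begin{equation}\label{eigen}
d\log(\alpha^l/\xi)=\frac{U\alpha}{\alpha}\,\vartheta\qquad\text{for }\alpha\neq0.
\end{equation}
Taking residues for an eigenvector $\alpha_1$ with eigenvalue $t_1$, we get
\begin{equation}\label{div}
\operatorname{div}\xi=l\operatorname{div}\alpha_1-t_1\operatorname{div}f.
\end{equation}
In particular $l\neq0$. If $U\alpha'=t\alpha'$ and $U\alpha=t\alpha+\alpha'$ with $\alpha'\neq0$, then (\ref{eigen}) gives $l\,d(\alpha/\alpha')=\vartheta$. This is impossible, as $\vartheta$ has non-zero residues. So $U$ has a basis of eigenvectors $\alpha_1,\ldots,\alpha_g$.

By (\ref{eigen}), the divisors of the functions $\alpha_j/\alpha_1$ are all proportional to $\operatorname{div}f$. Modulo constants, these functions therefore generate an infinite cyclic group. It follows that the canonical image of $C$ is rational, so $C$ is hyperelliptic. Effective canonical divisors are invariant under the involution. Hence so is $\operatorname{div}f$, being proportional to $\operatorname{div}(\alpha_2/\alpha_1)\neq0$, and so is $\operatorname{div}\xi$ by (\ref{div}). Thus every element of $\Lambda$, and in particular $\mu$, defines an invariant divisor.
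\end{proof}

\subsection{Partitions of Fixed Length}

We need a known bound for the locus of non-simple Jacobians, see \cite{CGT}.

\begin{lemma}\label{split}
Every component of $\mathcal S_N$ has codimension at least $g-1$ in $\Mg$.
\end{lemma}

\begin{proof}
Near a very general point of the component, the rational variation of Hodge structure on it splits into two non-zero orthogonal summands. Let $H^0(K_C)=V_1\oplus V_2$ be the induced splitting. The derivative of the period map is dual to the multiplication of differentials, so $V_1\cdot V_2$ lies in the conormal space. By Hopf's lemma, the span of these products has dimension at least $\dim V_1+\dim V_2-1=g-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GGL}(iii)]
Let $N$ be as in \S\ref{approx}. We may assume $|\mu|>N$. Let $X$ be a primitive non-hyperelliptic component contained in $\Exc$. By Lemma \ref{relations}, $X$ lies in no stratum $\Hg(\nu)$ with $|\nu|\leq N$. So it maps into $\mathcal S_N$. By (\ref{codim}) and Lemma \ref{split}, at a general point of $X$ we have
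$$h^0\Big(K_C-\sum x_i\Big)\geq g-1.$$
If $n\geq2$, this forces $x_1+x_2$ to move in a $g^1_2$. Then $X\subset\Hg(g-1,g-1,0,\ldots,0)$, which we have just ruled out.

Hence $n=1$ and $\mu=(k(2g-2))$. By (\ref{codim}) the image of $X$ in $\Mg$ has codimension $g-1$, so it is dense in a component of $\mathcal S_N$. By primitivity, $P_1$ has order exactly $k$ at a general point of $X$. Suppose that this happens for infinitely many $k$. Infinitely many of them share the same component of $\mathcal S_N$, and a very general curve $C$ in this component has infinitely many points $x$ for which $(2g-2)x-K_C$ is torsion. Embed $C$ in its Jacobian by subtracting a $(2g-2)$-th root of $K_C$. The image contains infinitely many torsion points, contrary to Raynaud's theorem \cite{Ra}.
\end{proof}

\subsection{Long Partitions}

For each $g\geq2$ there is an integer $n_0(g)$ such that $\mathcal M_{g,n}$ is of general type for $n\geq n_0(g)$. This is proved in \cite{BM} for $g=2$, in \cite{dP} for $g=3$ and in \cite{Lo} for $g\geq4$.

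\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $n\geq\max\{2g-1,\,n_0(g)+g\}$, and take a general point of a primitive component $X$. No non-zero holomorphic differential vanishes at all the $x_i$. So there is a set $I$ of $g$ indices with $h^0(K_C-\sum_{i\in I}x_i)=0$. By (\ref{codim}), the map $X\to\mathcal M_{g,n-g}$ is dominant. Both spaces have dimension $2g-3+n$, so this map is generically finite and $X$ is of general type.

Finitely many lengths remain. For each of them, parts (i) and (iii) of Theorem \ref{GGL} leave only finitely many exceptional partitions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{allgenera}]
By Theorem \ref{main} we may assume $g\geq24$, so that $\Mg$ is of general type \cite{HM,EH}. A component of a general fibre of $X\to\Mg$ is a subvariety of $C^n$, so it is a point or a variety of general type. The Kodaira dimension is additive over a base of general type \cite{Vi}. Applying this to the Stein factorization, we conclude that $X$ is of general type.
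\end{proof}

\begin{thebibliography}{BDPP}

\bibitem[AA]{AA} P. Apisa and J. Aygun, \emph{Components of strata of $k$-differentials and their orbit closures}, arXiv:2604.26177.

\bibitem[ACV]{ACV} D. Abramovich, A. Corti and A. Vistoli, \emph{Twisted bundles and admissible covers}, Comm. Algebra \textbf{31} (2003).

\bibitem[Ba]{Ba} I. Barros, \emph{Uniruledness of strata of holomorphic differentials in small genus}, Adv. Math. \textbf{333} (2018).

\bibitem[BB]{BB} D. Brotbek and Y. Brunebarbe, \emph{Arakelov--Nevanlinna inequalities for variations of Hodge structures and applications}, arXiv:2007.12957.

\bibitem[BCM]{BCM} A. Bud, D. Chen and M. M\"oller, \emph{The Kodaira dimension of even spin strata of Abelian differentials}, arXiv:2410.18719.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

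\bibitem[BL]{BL} C. Birkenhake and H. Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[BM]{BM} I. Barros and S. Mullane, \emph{The Kodaira classification of the moduli of hyperelliptic curves}, arXiv:2106.13774.

\bibitem[Bo]{Bo} C. Boissy, \emph{Connected components of the strata of the moduli space of meromorphic differentials}, Comment. Math. Helv. \textbf{90} (2015).

\bibitem[Br1]{Br20} Y. Brunebarbe, \emph{A strong hyperbolicity property of locally symmetric varieties}, arXiv:1606.03972.

\bibitem[Br2]{Br20b} Y. Brunebarbe, \emph{Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures}, arXiv:2007.12965.

\bibitem[Bu1]{Bu21} A. Bud, \emph{Maximal gonality on strata of differentials and uniruledness of strata in low genus}, Bull. Lond. Math. Soc. \textbf{53} (2021).

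\bibitem[Bu2]{Bu24} A. Bud, \emph{Brill--Noether loci and strata of differentials}, arXiv:2402.11599.

\bibitem[CCM]{CCM} D. Chen, M. Costantini and M. M\"oller, \emph{On the Kodaira dimension of moduli spaces of Abelian differentials}, arXiv:2204.11943.

\bibitem[CGT]{CGT} C. Ciliberto, G. van der Geer and M. Teixidor i Bigas, \emph{On the number of parameters of curves whose Jacobians possess nontrivial endomorphisms}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem[Co]{Co} M. Cornalba, \emph{On the projectivity of the moduli spaces of curves}, J. Reine Angew. Math. \textbf{443} (1993).

\bibitem[CP]{CP} F. Campana and M. P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem[CR]{CR} B. Carasca and V. Robu, \emph{Unirationality of meromorphic differential strata}, arXiv:2611.20182.

\bibitem[De]{De} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

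\bibitem[dP]{dP} R. de Preter, \emph{The Kodaira classification of the moduli space of pointed curves in genus $3$}, arXiv:2506.23812.

\bibitem[EH]{EH} D. Eisenbud and J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq23$}, Invent. Math. \textbf{90} (1987).

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Ge]{Ge} Q. Gendron, \emph{The Deligne--Mumford and the incidence variety compactifications of the strata of $\Omega\mathcal M_g$}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem[GG]{GG} Z. Gao and K. Gu, \emph{Uniformity in rational torsion and small points on abelian varieties}, arXiv:2608.22285.

\bibitem[Ha]{Ha} R. Harvey, \emph{Removable singularities for positive currents}, Amer. J. Math. \textbf{96} (1974).

\bibitem[HM]{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982).

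\bibitem[HS]{HS} M. Hindry and J. Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. \textbf{93} (1988).

\bibitem[KZ]{KZ} M. Kontsevich and A. Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. \textbf{153} (2003).

\bibitem[Lo]{Lo} A. Logan, \emph{The Kodaira dimension of moduli spaces of curves with marked points}, Amer. J. Math. \textbf{125} (2003).

\bibitem[LY]{LY} N. Looper and J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}, arXiv:2603.23396.

\bibitem[Mo]{Mo} N. Mok, \emph{Aspects of K\"ahler geometry on arithmetic varieties}, Proc. Sympos. Pure Math. \textbf{52}, Part 2 (1991).

\bibitem[MW]{MW} D. Masser and G. W\"ustholz, \emph{Zero estimates on group varieties I}, Invent. Math. \textbf{64} (1981).

\bibitem[Na]{Na} A. Nadel, \emph{The nonexistence of certain level structures on abelian varieties over complex function fields}, Ann. of Math. \textbf{129} (1989).

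\bibitem[NW]{NW} J. Noguchi and J. Winkelmann, \emph{Nevanlinna theory in several complex variables and Diophantine approximation}, Springer, 2014.

\bibitem[Ph]{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986).

\bibitem[Po]{Po} A. Polishchuk, \emph{Moduli spaces of curves with effective $r$-spin structures}, Contemp. Math. \textbf{403} (2006).

\bibitem[Ra]{Ra} M. Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. \textbf{71} (1983).

\bibitem[Sch]{Sch} J. Schmitt, \emph{Dimension theory of the moduli space of twisted $k$-differentials}, Doc. Math. \textbf{23} (2018).

\bibitem[Vi]{Vi} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. \textbf{1} (1983).

\end{thebibliography}

\end{document}
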